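\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{exa}[lemma]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fP}{\mathfrak{P}}
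\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\vl}{{\vec{\lambda}}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Ver}{\operatorname{Ver}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}

\begin{document}

\title[Frobenius pull-back of principal bundles]{A Verlinde formula for the Frobenius pull-back of principal bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple, simply connected algebraic group in very good characteristic $p$. We determine the degree of the generalized Verschiebung, that is, of Frobenius pull-back on the moduli space of principal $G$-bundles, for every smooth projective curve of genus at least $2$. The formula is uniform in the root system and includes the exceptional groups. To obtain it, we show that the numbers of dormant connections on general parabolic $G$-bundles form a semisimple $2$d TQFT of rank $p^{\operatorname{rk} G}$, and we identify its Frobenius algebra with an explicit quotient of the homology ring of the affine Grassmannian.
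\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In this paper we answer the following question: \emph{given a general principal $G$-bundle on a curve in characteristic $p>0$, how many $G$-bundles pull back to it under Frobenius?} Throughout, $G$ is a simple, simply connected algebraic group of rank $r$ over an algebraically closed field $k$ whose characteristic $p$ is very good for $G$. All counts are made with multiplicity. We first review the problem and then state the results.

\subsection*{0.1}
Let $X$ be a smooth projective curve of genus $g\geq 2$ over $k$, and let $F:X\to X'$ be its relative Frobenius morphism. A general $G$-bundle on $X$ is stable and has the center of $G$ as its automorphism group (cf.\ \cite{BH}). Write $M_G(X)$ for the moduli space of such bundles. Pull-back by $F$ defines a rational map
\[
\Ver_{G,X}: M_G(X')\dashrightarrow M_G(X),
\]
called the \emph{generalized Verschiebung}. It is the nonabelian counterpart of the Verschiebung isogeny of the Jacobian, which has degree $p^g$. Since $F^*$ destroys stability, $\Ver_{G,X}$ is not defined everywhere, and this makes its degree hard to compute.

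The published formulas concern $G=\mathrm{SL}_2$. In genus $2$, Osserman \cite{Os} and Lange--Pauly \cite{LP} found the value $(p^3+2p)/3$. In higher genus, Hoshi--Wakabayashi \cite{HW} gave an upper bound. Kondo--Wakabayashi \cite{KW} then computed the degree for a general curve by means of dormant opers of higher level, and Zhang \cite{Zh} put their answer in the form
\begin{equation}\label{eq:sl2}
\deg \Ver_{\mathrm{SL}_2,X}=p^{g-1}+\Big(\frac p2\Big)^{g-1}\sum_{j=1}^{p-1}\sin^{2-2g}\Big(\frac{j\pi}{2p}\Big).
\end{equation}
As noted by Pham--Pauly \cite{PP}, this formula has been established only for general $X$. To our knowledge, the degree has not been computed for any group outside type $A$. We treat all $G$ and all $X$.

\subsection*{0.2}
By Cartier descent, a $G$-bundle on $X'$ with pull-back $E$ is the same as a connection on $E$ which is \emph{dormant}, i.e., has zero $p$-curvature. It is useful to allow poles. Let $\Lambda$ be the coroot lattice and put
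\[
\Delta:=\Lambda/p\Lambda .
\]
Suppose that $X$ carries marked points $x_1,\dots,x_m$ and that $E$ carries a flag at each of them. A dormant logarithmic connection whose residues preserve the flags has an \emph{exponent} $\lambda_j\in\Delta$ at each $x_j$. We count the connections with given exponents.

Here is a small example. Take $G=\mathrm{SL}_3$, $p=2$, the trivial bundle on the $3$-pointed projective line, and all exponents equal to $\mathrm{diag}(1,0,1)$. If $A_1,A_2,A_3$ are the residues, then dormancy says that the $1-A_j$ are the projectors of a decomposition of $k^3$ into three lines. Such a decomposition is a triangle in $\bP^2$. The flags require its vertices to lie on three given lines and its sides to pass through three given points. This classical problem has two solutions.

\subsection*{0.3}
A bundle with flags is called \emph{very stable} if it has no nonzero nilpotent Higgs field (cf.\ \S\,\ref{ss:vs}). Let $W$ be the Weyl group, $w_\circ$ its longest element, and $\lambda^*:=-w_\circ\lambda$.

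\begin{intthm}[cf.\ Theorems \ref{thm:flat} and \ref{thm:fact}]\label{thm:A}
Let $g,m\geq 0$ and $\vl\in\Delta^m$.
\begin{itemize}
\item[(i)] Let $X$ be an irreducible, at worst nodal, $m$-pointed curve of arithmetic genus $g$. A general parabolic $G$-bundle on $X$ is very stable. The dormant connections with exponents $\vl$ on a very stable bundle form a finite scheme, whose length $N_g(\vl)$ depends neither on the curve nor on the bundle.
\item[(ii)] We have $N_{g+1}(\vl)=\sum_{\mu\in\Delta}N_g(\vl,\mu,\mu^*)$.
\end{itemize}
\end{intthm}

\subsection*{0.4}
To describe these numbers, we attach a polynomial $c_\lambda$ in $r$ variables to each $\lambda\in\Lambda$. Put $\fa:=\Lambda\otimes\bQ$. Let $P_1,\dots,P_r$ be homogeneous generators of the ring of $W$-invariant polynomials on $\fa$, and put
\[
R:=\bQ[z_1,\dots,z_r],\qquad P:=z_1P_1+\dots+z_rP_r .
\]
The affine Weyl group $W_{\mathrm{aff}}=W\ltimes\Lambda$ acts on the space $R[[\fa]]$ of formal power series on $\fa$ with coefficients in $R$ as follows. The group $W$ acts in the usual way, and $\lambda\in\Lambda$ acts as multiplication by $\exp(D_\lambda P)$, where $D_\lambda$ is the directional derivative. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $\theta$ the highest root, and $\alpha_0:=-\theta$. Let $s_0,\dots,s_r$ be the simple reflections of $W_{\mathrm{aff}}$. The Demazure--Lusztig operators
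\begin{equation}\label{eq:DL}
\T_i:=s_i+\alpha_i^{-1}(1-s_i)\qquad(0\leq i\leq r)
\end{equation}
define a second action $w\mapsto\T_w$ of $W_{\mathrm{aff}}$. We set
\begin{equation}\label{eq:c}
c_\lambda:=\text{the constant term of }\T_\lambda(1)\ \in R .
\end{equation}
These polynomials do not depend on $p$. They form a basis of $R$, which may be identified with the rational homology of the affine Grassmannian. We also need the sign $\epsilon:\Delta\to\{\pm1\}$ determined by $\epsilon(0)=1$ and by $\epsilon(s_i\lambda)=-\epsilon(\lambda)$ whenever $s_i\lambda\neq\lambda$.

\begin{intthm}[cf.\ Theorem \ref{thm:tqft}]\label{thm:B}
The span of the differences $c_\lambda-c_{\lambda+p\nu}$ $(\lambda,\nu\in\Lambda)$ is an ideal of $R$. Let $\cV$ be the quotient ring, with basis $e_\lambda:=\epsilon(\lambda)c_\lambda$ $(\lambda\in\Delta)$, and let $\tau:\cV\to\bQ$ be the coefficient of $e_0$. Then $(\cV,\tau)$ is a semisimple Frobenius algebra of dimension $p^r$, and the numbers $N_g(\vl)$ are the correlators of the corresponding $2$d TQFT:
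\[
N_g(\lambda_1,\dots,\lambda_m)=\tau(h^g e_{\lambda_1}\cdots e_{\lambda_m}),\qquad h:=\sum_{\mu\in\Delta}e_\mu e_{\mu^*}.
\]
\end{intthm}

\subsection*{0.5}
Diagonalizing this algebra answers the question with which we began.

\begin{intthm}[cf.\ Theorem \ref{thm:verlinde}]\label{thm:C}
The set
\[
\Sigma_p:=\{z\in\bC^r\mid c_{p\beta}(z)=1\ \text{for all }\beta\in W\theta^\vee\}
\]
has exactly $p^r$ elements. For every smooth projective curve $X$ of genus $g\geq2$,
\[
\deg\Ver_{G,X}=\sum_{z\in\Sigma_p}\Big(\sum_{\lambda\in\Lambda/p\Lambda}|c_\lambda(z)|^2\Big)^{g-1}.
\]
\end{intthm}

The functions $\lambda\mapsto c_\lambda(z)$ are eigenfunctions of a weighted adjacency operator on the $p^r$ alcoves of the $p$-fold dilated alcove (cf.\ Proposition \ref{prop:laplace}). For $\mathrm{SL}_2$ the alcoves form a path, and we recover \eqref{eq:sl2}, now for every curve. For $\mathrm{Sp}_4$ in characteristic $3$ we work out the formula in all genera; the degree is $657$ in genus $2$. We also treat all components of the moduli stack for the adjoint group (cf.\ Corollary \ref{cor:adjoint}).

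\subsection*{0.6}
The proof does not analyze the indeterminacy locus of $\Ver_{G,X}$. We compactify the space of dormant connections by nilpotent Higgs fields and take the Segre class of the compactification. This is a cohomology class on the stack of parabolic bundles with constant term $N_g(\vl)$. The main step (Proposition \ref{prop:hecke}) shows that a Hecke modification of the exponents acts on this class by one of the operators \eqref{eq:DL}. Both the factorization rule and the values in genus $0$ are deduced from this fact.

Several ingredients come from earlier work. Counting dormant objects by degeneration to nodal curves is due to Mochizuki \cite{Mo} and Wakabayashi \cite{Wa1,Wa2} in the case of opers. Our proof of semisimplicity is the positivity argument used for \cite[Theorem B]{Wa2}. Proposition \ref{prop:nilp} adapts the isotropy theorem of Laumon, Faltings and Ginzburg \cite{La,Fa,Gi}. The operators \eqref{eq:DL} come from the graded Hecke algebra \cite{Lu}. They compute Chern--Schwartz--MacPherson classes of Schubert cells \cite{AM,FGSX}, and Lemma \ref{lem:orth} is a form of the Hecke orthogonality of \cite{AMSS}. The proof that our quotient is a ring follows Peterson's idea of realizing the homology of the affine Grassmannian inside the nil-Hecke ring. Finally, $\cV$ resembles the fusion ring constructed by Furlan--Ganchev--Petkova \cite{FGP} for $\widehat{\mathfrak{sl}}_3$ at level $-3+3/p$; we do not use this resemblance.

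\subsection*{Notation and Conventions}
The prime $p$ is \emph{very good} if $p\nmid n+1$ in type $A_n$, $p>2$ in types $B,C,D$, $p>3$ in types $G_2,F_4,E_6,E_7$, and $p>5$ in type $E_8$. Fix a maximal torus and a Borel subgroup $T\subseteq B\subseteq G$, with Lie algebras $\ft\subseteq\fb\subseteq\fg$. The roots of the nilradical $\fn$ of $\fb$ are the positive ones, and $d:=\dim\fn$. We identify $\Delta$ with $\ft(\bF_p)$. For $\lambda\in\Delta$, let $W_\lambda$ be its stabilizer in $W$, and let $d_\lambda$ be the number of positive roots vanishing on it.

We use two consequences of the assumption on $p$ (cf.\ \cite[\S\S\,2 and 5]{Ja}). First, $\fg$ has a nondegenerate invariant symmetric form. Second, $\fg$ has finitely many nilpotent orbits, the centralizer of each nilpotent element $e$ is smooth, and this centralizer lies in a parabolic subgroup whose nilradical contains $e$.

Cycles on a stack are handled on its open substacks of finite type (cf.\ \cite{Kr}). We fix a prime $\ell\neq p$, omit Tate twists, and write $\widehat H^*(\fB):=\prod_nH^n(\fB,\bQ_\ell)$. A cycle on a smooth stack and its cohomology class are denoted by the same symbol.

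\section{Dormant connections on parabolic bundles}\label{s:dormant}

In this section, we show that the stack of dormant connections is smooth and that very stable bundles are dense. These two facts give Theorem \ref{thm:A}, (i).

\subsection{Parabolic bundles and connections}\label{ss:conn}
Let $\fM$ be the stack of irreducible projective curves of arithmetic genus $g$, with at worst nodes and with $m$ distinct smooth marked points. It is smooth and irreducible, and the smooth curves are dense in it. A \emph{parabolic bundle} on such a curve $X$ is a $G$-bundle $E$ together with a \emph{flag}, i.e., a $B$-reduction, of each fiber $E_{x_j}$. The stack $\fB_\fM$ of curves with a parabolic bundle is smooth over $\fM$ of relative dimension $(g-1)\dim G+md$. Its fiber over $X$ is denoted by $\fB_X$, or simply by $\fB$. As $G$ is simply connected, $\fB_X$ is connected for smooth $X$. Hence $\fB_\fM$ is irreducible.

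Put $\omega_{\log}:=\omega_X(\sum x_j)$, and regard its dual as a sheaf of derivations of $\cO_X$. For a scalar $\hbar$, an \emph{$\hbar$-connection} on $E$ is an $\cO_X$-linear rule $\nabla$ assigning to each local section $\partial$ of $\omega_{\log}^\vee$ a $G$-invariant derivation of $E$ that lifts $\hbar\partial$. For $\hbar=1$ this is a logarithmic connection. For $\hbar=0$ it is a Higgs field, i.e., a section of $\ad E\otimes\omega_{\log}$.

Let $t$ be a coordinate at a marked point. In a trivialization adapted to the flag, we may write
\[
\nabla(t\partial_t)=\hbar\,t\partial_t+A(t),\qquad A(t)\in\fg[[t]] .
\]
We call $\nabla$ \emph{parabolic} if the residue $A(0)$ lies in $\fb$ at every marked point. The image of $A(0)$ in $\fb/\fn=\ft$ is then the \emph{exponent}. The pairs $(\hbar,\nabla)$ with $\nabla$ parabolic form a vector space, which in families is locally the kernel of a map of vector bundles. Taking lines in these spaces gives a projective morphism
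\[
q:\fP\to\fB
\]
with a line bundle $\cO(1)$. The open substack $\{\hbar\neq0\}$ of $\fP$ classifies parabolic connections, and it is affine over $\fB$.

\'Etale locally, and also in families, $\omega_{\log}^\vee$ has a generator $\partial$ with $\partial^p=\partial$. One takes $t\partial_t$ at a marked point, $(1+t)\partial_t$ at another smooth point, and $x\partial_x-y\partial_y$ at a node. The condition
\begin{equation}\label{eq:dormant}
\nabla(\partial)^p=\hbar^{p-1}\nabla(\partial)
\end{equation}
is independent of this choice and defines a closed substack of $\fP$. A connection satisfying it is called \emph{dormant}. A Higgs field satisfying it is nilpotent.

\subsection{The stack of dormant connections}\label{ss:smooth}
The residue of a dormant connection satisfies $A^{[p]}=A$. For $H=G$ or $B$, the scheme of such elements of $\Lie H$ is $\Hom(\mu_p,H)$. It is smooth, its $H$-orbits are open, and each of them meets $\ft(\bF_p)$ (cf.\ \cite[Exp.\,IX and XI]{SGA}). For $G$, the orbits are
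\[
O_\lambda=G/L_\lambda\qquad(\lambda\in\Delta/W).
\]
Since $G$ is simply connected, $L_\lambda$ is connected and reductive, with Weyl group $W_\lambda$. For $B$, the solutions lying in $\lambda+\fn$ form the single orbit
\[
Y_\lambda=B/(B\cap L_\lambda).
\]
Thus the morphism $[Y_\lambda/B]\to[O_\lambda/G]$ is a fibration whose fiber is the flag variety of $L_\lambda$, of dimension $d_\lambda$.

For $\vl\in\Delta^m$, let $\fZ^{\vl}_\fM$ be the stack of curves with a parabolic bundle and a dormant parabolic connection of exponents $\vl$. Its fiber over a given curve is denoted by $\fZ^{\vl}$.

\begin{prop}\label{prop:smooth}
\begin{itemize}
\item[(i)] On the formal disc at a marked point, a dormant parabolic connection of exponent $\lambda$ has an adapted trivialization in which $\nabla(t\partial_t)=t\partial_t+\lambda$.
\item[(ii)] The stack $\fD$ of curves with a $G$-bundle and a dormant connection is smooth over $\fM$.
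\item[(iii)] The stack $\fZ^{\vl}_\fM$ is smooth over $\fM$ of pure relative dimension $(g-1)\dim G+md$.
\end{itemize}
\end{prop}

\begin{proof}
A derivation $\partial$ with $\partial^p=\partial$ on an affine scheme $U$ is an action of $\mu_p$. By \eqref{eq:dormant}, a $G$-bundle with a dormant connection on $U$ is then a $G$-bundle on $[U/\mu_p]$. Quasi-coherent sheaves on this stack have no higher cohomology. Consequently, such bundles, and isomorphisms between them, extend along equivariant nilpotent thickenings.

For (i), choose the trivialization at $t=0$ so that the residue is $\lambda$. This is an equivariant isomorphism with the model at $t=0$, and it extends to the formal disc.

For (ii), consider a small deformation of the curve. We have just seen that $(E,\nabla)$ extends \'etale locally, uniquely up to isomorphism. The automorphisms of an extension are given by the sheaf $(\ad E)^\nabla$ of horizontal sections. This is a coherent sheaf on the curve $X'$, so the obstruction group $H^2((\ad E)^\nabla)$ is zero. Hence $\fD$ is smooth over $\fM$, of relative dimension $-\chi((\ad E)^\nabla)$.

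For (iii), note that $\fZ^{\vl}_\fM$ is a fibration over an open and closed substack of $\fD$, with fiber the product of the flag varieties of the $L_{\lambda_j}$. It is therefore smooth over $\fM$, and we may compute its relative dimension on a smooth curve. The map $F^*((\ad E)^\nabla)\to\ad E$ is an isomorphism away from the marked points, by Cartier's theorem \cite[Theorem 5.1]{Ka}. By (i), the horizontal sections at $x_j$ are generated by $\ft$ and the $t^{n_\alpha}\fg_\alpha$, where $0\leq n_\alpha<p$ and $n_\alpha\equiv-\alpha(\lambda_j)$. We have $n_\alpha+n_{-\alpha}=p$ whenever $\alpha(\lambda_j)\neq0$. So $(\ad E)^\nabla$ has degree $-\sum_j(d-d_{\lambda_j})$, and
\[
-\chi((\ad E)^\nabla)=(g-1)\dim G+\sum_j(d-d_{\lambda_j}).
\]
Adding the fiber dimension $\sum_jd_{\lambda_j}$ gives the assertion.
\end{proof}

\subsection{Very stable bundles}\label{ss:vs}
Let $\ad_{\mathrm{par}}E\subseteq\ad E$ be the sheaf of sections preserving the flags. By Serre duality, the dual of $H^1(\ad_{\mathrm{par}}E)$ is the space of Higgs fields with residues in $\fn$. A nilpotent parabolic Higgs field has its residues in $\fn$. A parabolic bundle is \emph{very stable} if it has no such field other than $0$.

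\begin{prop}\label{prop:nilp}
For every curve $X$ in $\fM$, the closed substack of $\fP$ consisting of lines of nilpotent Higgs fields has dimension less than $\dim\fB_X$. In particular, the very stable bundles form a dense open substack of $\fB_X$.
\end{prop}

\begin{proof}
Let $U\to\fB_X$ be a smooth chart. The nilpotent parabolic Higgs fields form a closed cone in $T^*U$. Let $V$ be an irreducible component of this cone, with its reduced structure. It suffices to show that the Liouville form vanishes at the generic point of $V$. Indeed, $V$ is then isotropic, so $\dim V\leq\dim U$.

Let $K$ be a separable closure of $k(V)$, and let $(E,\varphi)$ be the corresponding object on $X_K$. The value of the Liouville form on a $k$-derivation $v$ of $K$ is the pairing of $\varphi$ with the Kodaira--Spencer class of $v$. This class is represented by the differences of local lifts of $v$ to invariant derivations of $E$ preserving the flags.

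Choose a rational trivialization of $\omega_X$. At the generic point of $X_K$, the field $\varphi$ takes its value in one nilpotent orbit. By the facts recalled in the conventions, this orbit maps equivariantly to $G/Q$ for a parabolic subgroup $Q$. We obtain a generic $Q$-reduction of $E$ whose nilradical contains $\varphi$. It extends to a reduction $E_Q$ on the normalization of $X_K$.

We claim that the local lifts of $v$ can be chosen to preserve $E_Q$ as well. This is clear at an unmarked smooth point. Let $x$ be a marked point or a node. The fiber $E_x$ then has two parabolic reductions: the flag and $E_Q$ in the first case, and the values of $E_Q$ on the two branches in the second. By the Bruhat decomposition over $K$, there is a trivialization of $E_x$ in which both are defined over $k$. So $v$ has a lift to $E_x$ preserving both. Extend it to a lift $D$ near $x$. The failure of $D$ to preserve $E_Q$ is a section of $\ad E/\ad E_Q$ on the normalization, and it vanishes at the points over $x$. Lift it to a section of $\ad E$ vanishing at those points. This section descends to $X_K$, and subtracting it from $D$ proves the claim.

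With these lifts, the Kodaira--Spencer cocycle takes values in $\ad E_Q$. Since $\Lie Q$ is orthogonal to its nilradical, the pairing with $\varphi$ is zero.
\end{proof}

\subsection{The numbers $N_g(\vl)$}

\begin{thm}\label{thm:flat}
Over the very stable locus of $\fB_\fM$, the morphism $\fZ^{\vl}_\fM\to\fB_\fM$ is finite and flat of constant degree. We denote this degree by $N_g(\vl)$. If $X$ is smooth of genus $g\geq2$, then $\deg\Ver_{G,X}=N_g(\emptyset)$.
\end{thm}

\begin{proof}
The very stable locus is open, since its complement is the image of a closed substack under the projective morphism $q$. Consider the closed substack of $\fP$ defined by \eqref{eq:dormant} and by the condition that the exponents be $\hbar\vl$. Over the very stable locus it does not meet $\{\hbar=0\}$, so it equals $\fZ^{\vl}_\fM$ there. The morphism is thus projective and affine, hence finite. Its source and target are smooth of the same dimension by Proposition \ref{prop:smooth}, so it is flat. The degree is constant because $\fB_\fM$ is irreducible.

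For smooth $X$ and $m=0$, Cartier descent identifies the morphism with $F^*:\Bun_G(X')\to\Bun_G(X)$. Both stacks are generically gerbes over their moduli spaces, banded by the center of $G$. Hence the degree is that of $\Ver_{G,X}$.
\end{proof}

\section{Hecke modifications and Segre classes}\label{s:hecke}

In this section, $X$ is a smooth pointed curve. We refine $N_g(\vl)$ to a cohomology class on $\fB=\fB_X$, and we determine how this class changes when a simple affine reflection is applied to one exponent.

\subsection{The affine Weyl group}
Put $\widehat\alpha_i:=\alpha_i+\delta_{i0}$ and $\alpha_0^\vee:=-\theta^\vee$. The group $W_{\mathrm{aff}}$ acts transitively on $\Lambda$ and on $\Delta$, with
\[
s_i\lambda=\lambda-\widehat\alpha_i(\lambda)\,\alpha_i^\vee\qquad(0\leq i\leq r).
\]
Coroots are primitive in $\Lambda$. So $s_i$ fixes $\lambda\in\Delta$ if and only if $\widehat\alpha_i(\lambda)=0$ in $\bF_p$.

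\begin{lemma}\label{lem:sign}
There is a unique function $\epsilon:\Delta\to\{\pm1\}$ such that $\epsilon(0)=1$ and $\epsilon(s_i\lambda)=-\epsilon(\lambda)$ whenever $s_i\lambda\neq\lambda$. It satisfies
\[
\epsilon(\lambda^*)=\epsilon(\lambda),\qquad \epsilon(\lambda)\epsilon(-\lambda)=(-1)^{d-d_\lambda}.
\]
\end{lemma}

\begin{proof}
Uniqueness follows from transitivity. Let $\mathbf A$ be the fundamental alcove. The stabilizer of $0\in\Delta$ is $W\ltimes p\Lambda$, which has fundamental domain $p\mathbf A$. So each $\lambda\in\Delta$ equals $w\cdot0$ for a unique $w$ with $w^{-1}\mathbf A\subseteq p\mathbf A$. Let $\epsilon(\lambda)$ be the sign of this $w$. If the adjacent alcove $(s_iw)^{-1}\mathbf A$ lies in $p\mathbf A$, then $\epsilon(s_i\lambda)=-\epsilon(\lambda)$. Otherwise $w^{-1}s_iw$ is the reflection in a wall of $p\mathbf A$, and $s_i\lambda=\lambda$. This proves existence.

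The involution $*$ permutes the $s_i$, so uniqueness gives $\epsilon(\lambda^*)=\epsilon(\lambda)$. Now apply a reduced word for $w_\circ$ to $\lambda$, one letter at a time. The steps correspond to the positive roots, and a step moves the point exactly when its root is nonzero on $\lambda$. Hence $\epsilon(-\lambda)=\epsilon(w_\circ\lambda)=(-1)^{d-d_\lambda}\epsilon(\lambda)$.
\end{proof}

\subsection{Hecke correspondences}\label{ss:hecke}
Fix a marked point $x_j$. Each character of $T$ defines, by means of the flag at $x_j$, a line bundle on $\fB$. Taking first Chern classes, we regard polynomials on $\fa$ as cohomology classes on $\fB$.

Let $I\subseteq G(k[[t]])$ be the Iwahori subgroup defined by $B$, and let $I_i\supseteq I$ be the minimal parahoric subgroup attached to $s_i$. Relaxing the level structure at $x_j$ from $I$ to $I_i$ gives a $\bP^1$-fibration $\pi:\fB\to\fB_i$ over a stack of parahoric torsors (cf.\ \cite{He}). Its relative tangent bundle $T_\pi$ is associated with $\Lie I_i/\Lie I$, so $c_1(T_\pi)=-\alpha_i$. The stack
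\[
\fH:=\fB\times_{\fB_i}\fB
\]
classifies pairs $(y,y')$ in which $y'$ is obtained from $y$ by a modification at $x_j$ lying in $I_i/I$. Denote its projections by $\pi_1$ and $\pi_2$. We define operators on $\widehat H^*(\fB)$ by
\[
\partial_i:=-\pi^*\pi_*=-\pi_{2*}\pi_1^*,\qquad s_i:=1-\alpha_i\partial_i,\qquad \T_i:=s_i+\partial_i .
\]
We add a superscript $(j)$ to classes and operators when the marked point needs to be specified.

The ring $\widehat H^*(\fB)$ is free over $\widehat H^*(\fB_i)$ with basis $1,\alpha_i$, and $\alpha_i^2$ is pulled back from $\fB_i$. Thus $s_i$ is the ring involution that fixes $\widehat H^*(\fB_i)$ and sends $\alpha_i$ to $-\alpha_i$. On polynomials on $\fa$ it acts as the linear reflection in $\alpha_i$.

\subsection{Segre classes}
Let $\overline\fZ{}^{\vl}$ be the closure of $\fZ^{\vl}$ in $\fP$, with its reduced structure. It has pure dimension $\dim\fB$. Its points with $\hbar=0$ are lines of nilpotent Higgs fields. Put $\zeta:=c_1(\cO(1))$.

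\begin{defi}
The \emph{Segre class} of $\fZ^{\vl}$ is
\[
\sigma^{\vl}:=\sum_{n\geq0}q_*\big(\zeta^n\cap[\overline\fZ{}^{\vl}]\big)\in\widehat H^*(\fB).
\]
We also put $\epsilon(\vl):=\prod_j\epsilon(\lambda_j)$ and $\widetilde\sigma^{\vl}:=\epsilon(\vl)\,\sigma^{\vl}$.
\end{defi}

The $n$-th term of this sum has degree $2n$. By Theorem \ref{thm:flat}, the term of degree $0$ is $N_g(\vl)$.

\begin{prop}\label{prop:hecke}
Let $s_i\vl$ be obtained from $\vl$ by applying $s_i$ to the $j$-th exponent. Then
\[
\T_i^{(j)}\,\widetilde\sigma^{\vl}=\widetilde\sigma^{s_i\vl}\qquad(0\leq i\leq r).
\]
\end{prop}

\begin{proof}
A point of $\pi_1^*\fP$ is a pair $(y,y')$ together with a parabolic $\hbar$-connection on $y$, up to scalar. In a trivialization adapted to $y'$, this connection takes the form $\hbar t\partial_t+A'(t)$ with $A'\in\Lie I_i$. The class of $A'$ modulo $\Lie I$ depends linearly on $(\hbar,\nabla)$. It therefore defines a section
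\[
b\in H^0\big(\pi_1^*\fP,\ \cO(1)\otimes\pi_2^*T_\pi\big).
\]
On the zero locus of $b$, the connection is also parabolic on $y'$. Sending it to this connection on $y'$ defines a proper morphism $\rho$ from the zero locus to $\fP$. It lies over $\pi_2$ and preserves $\cO(1)$. It also preserves dormancy and nilpotency, since these can be tested away from $x_j$.

We compute $b$ at a point of $\fZ^{\vl}$. Write $\lambda:=\lambda_j$, and use the normal form of Proposition \ref{prop:smooth}, (i). The line $I_i/I$ consists of the cosets of $u(c)$ for $c\in k$ and of $\dot s_i$. Here $u(c)=u_{-\alpha_i}(ct^{-\delta_{i0}})$ is the affine root subgroup, with tangent vector $e$, and $\dot s_0=\theta^\vee(t)^{-1}\dot s_\theta$. We have
\begin{align*}
u(c)^{-1}(t\partial_t+\lambda)\,u(c)&=t\partial_t+\lambda-\widehat\alpha_i(\lambda)\,c\,e,\\
\dot s_i^{-1}(t\partial_t+\lambda)\,\dot s_i&=t\partial_t+s_i\lambda .
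\end{align*}

Suppose first that $s_i\lambda=\lambda$, so that $\widehat\alpha_i(\lambda)=0$. Then the connection is parabolic of exponent $\lambda$ on every $y'$. This identifies $\pi_1^*\overline\fZ{}^{\vl}$ with $\pi_2^*\overline\fZ{}^{\vl}$, whence $\pi_1^*\sigma^{\vl}=\pi_2^*\sigma^{\vl}$. It follows that $\partial_i\sigma^{\vl}=0$ and $\T_i\sigma^{\vl}=\sigma^{\vl}$, as required.

Suppose next that $s_i\lambda\neq\lambda$. On $I_i/I$, the section $b$ has a simple zero at $c=0$ and also vanishes at $\dot s_i$. As $T_\pi$ has degree $2$ on this line, the second zero is simple too. Hence the zero locus of $b$ on $\pi_1^*\fZ^{\vl}$ consists of two disjoint reduced sections over $\fZ^{\vl}$. The morphism $\rho$ maps the first isomorphically onto $\fZ^{\vl}$. It maps the second isomorphically onto $\fZ^{s_i\vl}$, the inverse being given by the same construction for $s_i\vl$.

The divisor of $b$ on $\pi_1^*\overline\fZ{}^{\vl}$ may have further components, contained in $\{\hbar=0\}$. They have dimension $\dim\fB$, and $\rho$ maps them into the substack of lines of nilpotent Higgs fields. By Proposition \ref{prop:nilp}, their push-forwards are zero. Therefore
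\[
\rho_*[\operatorname{div}b]=[\overline\fZ{}^{\vl}]+[\overline\fZ{}^{s_i\vl}].
\]
The class of $\operatorname{div}b$ is $\zeta-\pi_2^*\alpha_i$. Multiply both sides by $(1-\zeta)^{-1}$, push forward to $\fB$, and use the identity
\[
\frac{\zeta-\alpha_i}{1-\zeta}=\frac{1-\alpha_i}{1-\zeta}-1 .
\]
This gives
\[
\sigma^{\vl}+\sigma^{s_i\vl}=\pi_{2*}\Big((1-\pi_2^*\alpha_i)\,\pi_1^*\sigma^{\vl}-N_g(\vl)\Big)=-(1-\alpha_i)\,\partial_i\sigma^{\vl}.
\]
Since $\T_i=1+(1-\alpha_i)\partial_i$, we conclude that $\T_i\sigma^{\vl}=-\sigma^{s_i\vl}$. The sign is absorbed by $\epsilon$.
\end{proof}

\section{Factorization}\label{s:fact}

In this section, we prove Theorem \ref{thm:A}, (ii). The connections on a nodal curve are counted by an integral of a Segre class over the flag variety. Proposition \ref{prop:hecke} converts this integral into a sum of degrees.

\subsection{An orthogonality relation}
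Let $C:=H^*(G/B,\bQ)$, the quotient of the polynomial ring on $\fa$ by $(P_1,\dots,P_r)$. The operators $\T_1,\dots,\T_r$ satisfy the Coxeter relations (cf.\ \cite{Lu,AM}), so they define operators $\T_u$ on $C$ for $u\in W$. Let $\ev_u(f)$ be the constant term of $\T_uf$.

\begin{lemma}\label{lem:orth}
The functionals $\ev_u$ $(u\in W)$ form a basis of the dual of $C$. For $f,f'\in C$,
\[
\int_{G/B}ff'\prod_{\alpha>0}(1+\alpha)=(-1)^d\sum_{u\in W}\ev_u(f)\,\ev_{w_\circ u}(f').
\]
\end{lemma}

\begin{proof}
Write $\langle f,f'\rangle$ for the left-hand side. The class $(1-\alpha_i)\prod_{\alpha>0}(1+\alpha)$ is $s_i$-invariant, and $\partial_i$ is self-adjoint for the Poincar\'e pairing. Hence $\T_i=1+(1-\alpha_i)\partial_i$ is self-adjoint for $\langle\,,\rangle$. Put $f_u:=\T_u^{-1}[\mathrm{pt}]$. Then $\langle f_u,f\rangle=\ev_u(f)$, and so
\[
\langle f_u,f_v\rangle=\ev_{uv^{-1}}[\mathrm{pt}].
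\]
Each $\T_i$ lowers polynomial degrees by at most one, so this number is zero unless $uv^{-1}=w_\circ$. In that case it is obtained by applying the $\partial_i$ to $[\mathrm{pt}]$ along a reduced word for $w_\circ$, which gives $(-1)^d$. Thus $(f_u)_u$ and $((-1)^df_{w_\circ u})_u$ are dual bases, and both assertions follow.
\end{proof}

\subsection{Gluing at a node}

\begin{thm}\label{thm:fact}
For $g\geq0$ and $\vl\in\Delta^m$, we have $N_{g+1}(\vl)=\sum_{\mu\in\Delta}N_g(\vl,\mu,\mu^*)$.
\end{thm}

\begin{proof}
Let $X$ be a smooth curve of genus $g$ with marked points $x_1,\dots,x_m$, $x_+$, $x_-$. Let $X_0$ be obtained from $X$ by identifying $x_+$ with $x_-$. An $\hbar$-connection on a bundle over $X_0$ is an $\hbar$-connection on its pull-back to $X$ whose residues $A_\pm$ at $x_\pm$ satisfy $A_++A_-=0$.

Let $\fU\subseteq\fB_{X_0}$ be the very stable locus. It is connected, since $\fB_{X_0}$ is fibered with fiber $G$ over the stack of bundles on $X$ with flags at $x_1,\dots,x_m$. For $\mu\in\Delta$, let $\fZ(\mu)\to\fU$ be the stack of dormant connections on $X_0$ with exponents $\vl$ and with $A_+\in O_\mu$. It is open and closed in the stack of all dormant connections with exponents $\vl$ over $\fU$. So it is finite and flat over $\fU$, say of degree $n(\mu)$. By Theorem \ref{thm:flat},
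\begin{equation}\label{eq:sum}
N_{g+1}(\vl)=\sum_{\mu\in\Delta/W}n(\mu).
\end{equation}

Let $\fU^+\to\fU$ be the bundle of flags at the node. Pulling back to $X$, and using this flag at both $x_+$ and $x_-$, gives a smooth morphism $\nu:\fU^+\to\fB_X$. Put
\[
\fY:=\nu^*\fZ^{\vl,\mu,-\mu},\qquad\overline\fY:=\nu^*\overline\fZ{}^{\vl,\mu,-\mu}.
\]
These stacks have dimension $\dim\fU+d$. On $\overline\fY$ the exponents at $x_+$ and $x_-$ add up to zero. So $A_++A_-$ is a section of $\fn_E\otimes\cO(1)$, where $\fn_E$ is the vector bundle of rank $d$ associated with $\fn$ and the flag at the node. We compute in two ways the push-forward to $\fU$ of
\begin{equation}\label{eq:euler}
c_d(\fn_E\otimes\cO(1))\cap[\overline\fY].
\end{equation}

We first use the zero locus of the section. It does not meet $\{\hbar=0\}$, because such a point would be a nonzero nilpotent Higgs field on a very stable bundle over $X_0$. To describe it inside $\fY$, consider the morphism
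\[
(A_+,-A_-):\fY\to[(Y_\mu\times Y_\mu)/B].
\]
This morphism is smooth. Indeed, it is the base change, along the diagonal of the classifying stack of $B$, of the morphism $\fZ^{\vl,\mu,-\mu}\to[Y_\mu/B]^2$; and the latter goes from a smooth stack to the classifying stack of a smooth group. Our section is pulled back from the difference map $Y_\mu\times Y_\mu\to\fn$, whose zero scheme is the diagonal. Hence the zero locus is smooth. It is the fibration over $\fZ(\mu)$ obtained by base change from $[Y_\mu/B]\to[O_\mu/G]$, so its fiber is the flag variety of $L_\mu$.

The excess bundle is associated with $\fn/T_\mu Y_\mu$. Its Chern roots are the positive roots of $L_\mu$, and their product has integral $(-1)^{d_\mu}|W_\mu|$ over the flag variety of $L_\mu$. By the excess intersection formula \cite[\S\,6.3]{Fu}, the push-forward of \eqref{eq:euler} is
\begin{equation}\label{eq:first}
(-1)^{d_\mu}\,|W_\mu|\,n(\mu)\,[\fU].
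\end{equation}

We now expand the Chern class instead. By the definition of the Segre class, the coefficient of $[\fU]$ is
\[
\int_{G/B}\nu^*\sigma^{\vl,\mu,-\mu}\prod_{\alpha>0}(1+\alpha),
\]
where the integral is taken over one fiber of $\fU^+\to\fU$. This fiber maps to $\fB_X$ through the diagonal of $G/B\times G/B$, the variety of flags at $x_+$ and $x_-$ on a fixed bundle. Restriction to $G/B\times G/B$ commutes with the operators $\T_i^{(\pm)}$ for $1\leq i\leq r$. By Lemma \ref{lem:orth}, the integral is therefore the term of degree $0$ in
\[
(-1)^d\sum_{u\in W}\T_u^{(+)}\T_{w_\circ u}^{(-)}\,\sigma^{\vl,\mu,-\mu}.
\]
Here we may use any words for $u$ and $w_\circ u$. By Proposition \ref{prop:hecke}, this class equals
\[
(-1)^d\,\epsilon(\mu)\epsilon(-\mu)\sum_{u\in W}\epsilon(u\mu)\,\epsilon((u\mu)^*)\,\sigma^{\vl,u\mu,(u\mu)^*}.
\]
By Lemma \ref{lem:sign}, its term of degree $0$ is $(-1)^{d_\mu}\sum_{u}N_g(\vl,u\mu,(u\mu)^*)$.

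Comparing with \eqref{eq:first}, we find $n(\mu)=\sum_{\mu'\in W\mu}N_g(\vl,\mu',\mu'^*)$. The theorem now follows from \eqref{eq:sum}.
\end{proof}

\section{Dormant connections on the projective line}\label{s:genus0}

In this section, we compute $N_0(\vl)$. Proposition \ref{prop:hecke} allows us to move all exponents to zero. The operators involved can be followed explicitly, since the cohomology of $\fB$ is generated by tautological classes.

\subsection{The polynomials $c_\lambda$}
We first justify the definitions of \S\,0.4. On $R[[\fa]]$ we have $s_0f=\exp(D_{\theta^\vee}P)\,s_\theta f$. The polynomial $D_{\theta^\vee}P$ is anti-invariant under $s_\theta$, so it vanishes where $\theta$ does. Hence $\partial_i:=\alpha_i^{-1}(1-s_i)$ preserves $R[[\fa]]$ for every $i$, including $i=0$.

Each Coxeter relation among the $\T_i=s_i+\partial_i$ involves at most two indices. It is an identity in the twisted group algebra of a finite Weyl group of rank at most $2$, and so it holds by the finite case (cf.\ \cite{Lu,AM}). Thus $\T_w$ is defined for $w\in W_{\mathrm{aff}}$. These operators commute with multiplication by $R$ and by the $P_a$, so they act $R$-linearly on $C\otimes R$. Let
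\[
\ev_w:C\otimes R\to R
\]
send $f$ to the constant term of $\T_wf$. Since $\T_u1=1$ for $u\in W$, we have $\ev_w(1)=c_{w\cdot0}$.

\subsection{Tautological classes}
Let $X=\bP^1$. Each $P_a$ defines a characteristic class of the universal bundle on $X\times\Bun_G(X)$. Let $\gamma_a$ be its restriction to a point of $X$, and let $\kappa_a$ be its integral over $X$. By the theorem of Atiyah--Bott \cite{AB}, proved in positive characteristic by Heinloth--Schmitt \cite{HS},
\begin{equation}\label{eq:AB}
H^*(\Bun_G(\bP^1),\bQ_\ell)=\bQ_\ell[\gamma_1,\dots,\gamma_r,\kappa_1,\dots,\kappa_r]
\end{equation}
is a polynomial ring. Put $\kappa:=\sum_az_a\kappa_a$.

\begin{lemma}\label{lem:taut}
The operator $\T_i^{(j)}$ commutes with multiplication by the $\gamma_a$ and by the classes $f^{(j')}$ with $j'\neq j$. For $f\in R[[\fa]]$, we have
\[
\T_i^{(j)}\big(f^{(j)}e^\kappa\big)=(\T_if)^{(j)}e^\kappa .
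\]
\end{lemma}

\begin{proof}
The classes in the first assertion are pulled back from $\fB_i$, and so is $\kappa$ when $i\neq0$. As $s_i$ is a ring homomorphism and $\alpha_i$ is not a zero divisor, it remains to prove that
\begin{equation}\label{eq:s0}
s_0\kappa=\kappa+D_{\theta^\vee}P .
\end{equation}
By base change, we may assume that there is only one marked point $x$. Then \eqref{eq:AB} shows that $H^*(\fB)$ is a polynomial ring in the $\kappa_a$ over the ring of polynomials on $\fa$.

For $\lambda\in\Lambda$, let $y_\lambda$ be the parabolic bundle induced from the $T$-bundle $\cO(\lambda x)$. It gives a morphism to $\fB$ from the classifying stack of $T$, and the restriction of $\kappa_a$ along this morphism is $D_\lambda P_a$. These restrictions are jointly injective, because the Jacobian of $P_1,\dots,P_r$ is nonzero and $\Lambda$ is Zariski dense in $\fa$.

The fiber of $\fB\to\fB_0$ through $y_\lambda$ has one other $T$-fixed point $y'$, the modification by $\dot s_0$. Its underlying bundle is induced from $\cO((\lambda+\theta^\vee)x)$. Classes from $\fB_0$ have the same restriction to $y_\lambda$ and $y'$, while $\alpha_0$ has opposite restrictions. So the restriction of $s_0\kappa$ to $y_\lambda$ is the restriction of $\kappa$ to $y'$, namely $D_{\lambda+\theta^\vee}P$. This proves \eqref{eq:s0}.
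\end{proof}

\begin{lemma}\label{lem:basis}
\begin{itemize}
\item[(i)] The $\ev_w$ $(w\in W_{\mathrm{aff}})$ form a $\bQ$-basis of $\Hom_R(C\otimes R,R)$.
\item[(ii)] The $c_\lambda$ $(\lambda\in\Lambda)$ form a $\bQ$-basis of $R$.
\item[(iii)] For each $a\in R$ there are rational numbers $b_w$, almost all zero, such that $a\,c_\lambda=\sum_wb_w\,c_{w\lambda}$ for all $\lambda\in\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
These statements involve only the root system, so we may use the affine flag variety $\mathrm{Fl}$ of the complex group of the same type. Its rational cohomology is $C\otimes\bQ[\kappa_1,\dots,\kappa_r]$ (cf.\ \cite[\S\,4.11]{PS}). Its homology has the basis of Schubert classes. Up to sign, these are the functionals taking the term of degree $0$ after applying $\partial_w$, where $\partial_w$ is the product of the $\partial_i$ along a reduced word for $w$ (cf.\ \cite{KK}).

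Pairing with the classes $fe^\kappa$ identifies this homology with $\Hom_R(C\otimes R,R)$. The proof of Lemma \ref{lem:taut} applies over $\bC$, and it shows that the Schubert classes correspond to the functionals $f\mapsto\pm(\partial_wf)(0)$. Now $\T_i=1+(1-\alpha_i)\partial_i$. By the Leibniz rule, $\ev_w$ is $(\partial_w\,\cdot)(0)$ plus a rational combination of the functionals $(\partial_v\,\cdot)(0)$ with $v$ shorter than $w$. This proves (i).

Evaluating at $1$, we see from (i) that the $c_\lambda$ span $R$. An element of $C\otimes R$ fixed by $\T_1,\dots,\T_r$ is killed by $\partial_1,\dots,\partial_r$, so it lies in $R\cdot1$. Hence $\sum_{u\in W}\T_u$ has image $R\cdot1$. A relation $\sum_\lambda a_\lambda c_\lambda=0$ therefore gives $\sum_\lambda\sum_{u\in W}a_\lambda\ev_{\lambda u}=0$, where $\lambda u$ is the product in $W_{\mathrm{aff}}$. By (i), all $a_\lambda$ vanish. This proves (ii).

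For (iii), write $a\cdot\ev_1=\sum_wb_w\ev_w$ and evaluate at $\T_\lambda1$.
\end{proof}

\subsection{The correlators of genus zero}
By Lemma \ref{lem:basis}, (ii), there is a linear map $\tau:R\to\bQ$ with $\tau(c_\lambda)=1$ for $\lambda\in p\Lambda$ and $\tau(c_\lambda)=0$ otherwise.

\begin{prop}\label{prop:genus0}
\begin{itemize}
\item[(i)] For $\lambda,\mu\in\Delta$, we have $N_0(\lambda)=\delta_{\lambda,0}$ and $N_0(\lambda,\mu)=\delta_{\mu,\lambda^*}$.
\item[(ii)] Let $\lambda_1,\dots,\lambda_m\in\Lambda$, and let $\vl$ be their image in $\Delta^m$. Then
\[
\epsilon(\vl)\,N_0(\vl)=\tau(c_{\lambda_1}\cdots c_{\lambda_m}).
\]
\end{itemize}
\end{prop}

\begin{proof}
On the trivial bundle over $\bP^1$, the only connection with at most one logarithmic pole is the trivial one. With poles at $0$ and $\infty$, the connections are $t\partial_t+A$ with $A\in\fg$. Choose the flags at $0$ and $\infty$ to be $B$ and its opposite. Then a parabolic connection has $A\in\ft$, and its exponents are $A$ and $-w_\circ A$. It is dormant when $A\in\Delta$. The same description of Higgs fields shows that both parabolic bundles are very stable. This proves (i).

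For (ii), consider first the exponents $\vec0$. Since $Y_0=\{0\}$, the corresponding connections have no poles. So $\sigma^{\vec0}$ is the pull-back of the Segre class $\sigma\in\widehat H^*(\Bun_G(\bP^1))$ defined for $m=0$. We work modulo the ideal generated by the $\gamma_a$. This ideal is stable under all the $\T_i^{(j)}$ and contains no nonzero class of degree $0$. By \eqref{eq:AB}, $\sigma$ becomes a power series in the $\kappa_a$. Hence there is a linear map $\tau':R\to\bQ_\ell$, independent of $m$, such that
\[
\sigma\equiv\tau'(e^\kappa),
\]
where $\tau'$ is applied to the coefficients. Proposition \ref{prop:hecke} and Lemma \ref{lem:taut} now give
\[
\widetilde\sigma^{\vl}\equiv\tau'\Big(e^\kappa\prod_j(\T_{\lambda_j}1)^{(j)}\Big).
\]
In degree $0$ this reads $\epsilon(\vl)N_0(\vl)=\tau'(c_{\lambda_1}\cdots c_{\lambda_m})$. Taking $m=1$ and using (i), we find that $\tau'=\tau$.
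\end{proof}

\section{The $2$d TQFT and the degree of the Verschiebung}\label{s:tqft}

In this final section, we deduce Theorems \ref{thm:B} and \ref{thm:C}. We then reduce the evaluation of the formula to linear algebra and give examples.

\subsection{The Frobenius algebra}
Let $J\subseteq R$ be the span of the elements $c_\lambda-c_{\lambda+p\nu}$. The space $\cV:=R/J$ has the basis $e_\lambda:=\epsilon(\lambda)c_\lambda$ $(\lambda\in\Delta)$, and $\tau$ descends to it.

\begin{thm}\label{thm:tqft}
\begin{itemize}
\item[(i)] The subspace $J$ is an ideal. In $\cV$ we have
\[
\tau(e_\lambda e_\mu)=\delta_{\mu,\lambda^*},\qquad e_\lambda e_\mu=\sum_{\nu\in\Delta}N_0(\lambda,\mu,\nu^*)\,e_\nu .
\]
\item[(ii)] Put $h:=\sum_\mu e_\mu e_{\mu^*}$. Then $N_g(\vl)=\tau(h^ge_{\lambda_1}\cdots e_{\lambda_m})$ for all $g$ and $\vl$.
\item[(iii)] The algebra $\cV$ is semisimple. Every character $\chi:\cV\to\bC$ satisfies $\chi(e_{\lambda^*})=\overline{\chi(e_\lambda)}$.
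\end{itemize}
\end{thm}

\begin{proof}
The action of $W_{\mathrm{aff}}$ preserves congruence modulo $p\Lambda$. So $J$ is an ideal by Lemma \ref{lem:basis}, (iii). Proposition \ref{prop:genus0} gives (ii) for $g=0$, and also the first formula in (i). The second formula in (i) follows by pairing $e_\lambda e_\mu$ with the dual basis $(e_{\nu^*})_\nu$. Assertion (ii) for arbitrary $g$ follows by induction from Theorem \ref{thm:fact}.

For (iii) we argue as in the proof of \cite[Theorem B]{Wa2}. The group $G$ has an automorphism that preserves $T$ and $B$ and induces $*$ on $\Lambda$. Hence $N_0(\lambda^*,\mu^*,\nu^*)=N_0(\lambda,\mu,\nu)$. Give $\cV\otimes\bC$ the Hermitian inner product for which the $e_\lambda$ are orthonormal. By (i) and the symmetry of $N_0$, multiplication by $e_{\lambda^*}$ is adjoint to multiplication by $e_\lambda$. So the multiplication operators are commuting normal operators, and they can be diagonalized simultaneously. Both claims follow.
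\end{proof}

\subsection{The Verlinde formula}

\begin{thm}\label{thm:verlinde}
The characters of $\cV$ are the evaluations at the points of $\Sigma_p$. In particular, $|\Sigma_p|=p^r$, and for $z\in\Sigma_p$ the number $c_\lambda(z)$ depends only on the class of $\lambda$ in $\Delta$. For all $g$ and $\vl$,
\[
N_g(\vl)=\epsilon(\vl)\sum_{z\in\Sigma_p}\Big(\sum_{\mu\in\Delta}|c_\mu(z)|^2\Big)^{g-1}\prod_{j=1}^mc_{\lambda_j}(z).
\]
For $m=0$ and $g\geq2$, this is the degree of $\Ver_{G,X}$ for every smooth projective curve $X$ of genus $g$.
\end{thm}

\begin{proof}
A character of $\cV$ is a point $z\in\bC^r$ at which $J$ vanishes. Such a point lies in $\Sigma_p$, since $c_0=1$. Conversely, let $z\in\Sigma_p$, and specialize the operators $\T_w$ at $z$. For $u\in W$ we have
\[
\ev_u(\T_{p\theta^\vee}1)=c_{pu\theta^\vee}(z)=1=\ev_u(1).
\]
By Lemma \ref{lem:orth}, $\T_{p\theta^\vee}1=1$ in $C\otimes\bC$. So the stabilizer of $1$ contains $W$ and $p\theta^\vee$. Since $W\theta^\vee$ generates $\Lambda$, it contains $p\Lambda$. Thus $J$ vanishes at $z$. The number of characters is $p^r$ by semisimplicity.

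As $(e_\mu)$ and $(e_{\mu^*})$ are dual bases, $\tau(ah)$ is the trace of multiplication by $a$ on $\cV$. This trace is $\sum_{z\in\Sigma_p}a(z)$. By Theorem \ref{thm:tqft}, (iii), we have $h(z)=\sum_\mu|c_\mu(z)|^2>0$, so $h$ is invertible. Taking $a=h^{g-1}\prod_je_{\lambda_j}$ gives the formula. The last assertion follows from Theorem \ref{thm:flat}.
\end{proof}

Let $G_{\mathrm{ad}}$ be the adjoint group of $G$ and $\Lambda_{\mathrm{ad}}$ its cocharacter lattice. The components of $\Bun_{G_{\mathrm{ad}}}(X)$ are indexed by $\Lambda_{\mathrm{ad}}/\Lambda$. Each class has a unique representative $\varpi$ which is zero or a minuscule fundamental coweight. Since $p$ is very good, $\Lambda_{\mathrm{ad}}/p\Lambda_{\mathrm{ad}}=\Delta$, so $\varpi$ may be regarded as an exponent.

\begin{cor}\label{cor:adjoint}
Let $X$ be a smooth projective curve of genus $g$. The scheme of dormant connections on a general $G_{\mathrm{ad}}$-bundle in the component $\varpi$ has length $N_g(\varpi)$.
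\end{cor}

\begin{proof}
Choose a point $x$ and a flag at $x$. Dormant connections without poles are the same as dormant connections of exponent $0$ at $x$. For a suitable $w\in W$, the element $\dot w\,\varpi(t)$ of the loop group normalizes the Iwahori subgroup. Modification by this element identifies the parabolic bundles in the component $\varpi$ with those in the neutral component. It transforms $t\partial_t$ into $t\partial_t+\varpi$. Finally, bundles in the neutral component lift to $G$, and the lift has the same connections, since $G\to G_{\mathrm{ad}}$ is \'etale.
\end{proof}

\subsection{Eigenfunctions on the dilated alcove}
For $z\in\Sigma_p$, define a function $f_z$ on $\Delta$ by $f_z(\lambda):=c_\lambda(z)$. These functions form a basis of $\bC^\Delta$. Write $\theta^\vee=\sum_{i=1}^rn_i\alpha_i^\vee$ and $n_0:=1$, and define
\[
(Lf)(\lambda):=\sum_{i=0}^rn_i\,f(s_i\lambda).
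\]
If $\Delta$ is identified with the set of alcoves in $p\mathbf A$, as in Lemma \ref{lem:sign}, then $L$ is a weighted adjacency operator in which boundary walls count as loops.

\begin{prop}\label{prop:laplace}
\begin{itemize}
\item[(i)] Each $f_z$ is an eigenfunction of $L$. Hence, if $L$ has simple spectrum, then
\[
\deg\Ver_{G,X}=\sum_f|f(0)|^{2-2g},
\]
where $f$ runs over an orthonormal basis of eigenfunctions of $L$.
\item[(ii)] Each $f_z$ is a linear combination of the characters in a single $W$-orbit in $\Hom(\Delta,\bC^\times)$. So the $f_z$ can be found within blocks of size at most $|W|$, whatever the value of $p$.
\end{itemize}
\end{prop}

\begin{proof}
From \eqref{eq:DL} we compute, for $1\leq i\leq r$,
\[
\ev_{s_i}(f)=f(0)+D_{\alpha_i^\vee}f(0),\qquad \ev_{s_0}(f)=c_{\theta^\vee}f(0)-D_{\theta^\vee}f(0).
\]
The derivatives cancel in the weighted sum, so
\[
\sum_{i=0}^rn_i\ev_{s_i}=\Big(c_{\theta^\vee}+\sum_{i=1}^rn_i\Big)\ev_1 .
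\]
Evaluating at $\T_\lambda1$ gives the first assertion of (i). The second follows from Theorem \ref{thm:verlinde}, since $f_z(0)=1$.

By Lemma \ref{lem:basis}, (iii), the $f_z$ are joint eigenfunctions, with distinct joint eigenvalues, of operators coming from the group algebra of $W_{\mathrm{aff}}$. Such operators preserve the span of each $W$-orbit of characters of $\Delta$. This proves (ii).
\end{proof}

\begin{exa}
Let $G=\mathrm{SL}_2$. The graph is a path with vertices $0,\dots,p-1$ and a loop at each end. Its eigenfunctions are
\[
n\longmapsto\cos\frac{(2n+1)j\pi}{2p}\qquad(0\leq j\leq p-1),
\]
with distinct eigenvalues $2\cos(j\pi/p)$. Their squared norms are $p$ for $j=0$ and $p/2$ otherwise. This gives \eqref{eq:sl2} for every curve. For $\mathrm{PGL}_2$-bundles of odd degree in genus $2$, Corollary \ref{cor:adjoint} gives $(p^3+5p)/6$.
\end{exa}

\begin{exa}
Let $G=\mathrm{SL}_3$ and $p=2$. The graph has a central vertex $\theta^\vee$, joined to three vertices $0,\alpha_1^\vee,\alpha_2^\vee$ with two loops each. The identity in the proof of Proposition \ref{prop:laplace} gives
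\[
e_{\theta^\vee}^2=e_0+e_{\alpha_1^\vee}+e_{\alpha_2^\vee}+2e_{\theta^\vee}.
\]
The coefficient $2$ is the number of triangles found in \S\,0.2.
\end{exa}

\begin{exa}
Let $G=\mathrm{Sp}_4$ and $p=3$. Then $\Delta=(\bZ/3\bZ)^2$ and
\[
(Lf)(a,b)=f(1-a,b)+f(b,a)+f(a,-b).
\]
The blocks have sizes $1$, $4$, $4$. The diagonal entry of $(y-L)^{-1}$ at the origin is
\begin{multline*}
\frac1{9(y-3)}+\Big(\frac1{36y}+\frac1{12(y-2)}+\frac{2y+1}{6(y^2-2y-2)}\Big)\\
+\Big(\frac1{6(y-1)}+\frac{5y^2+4y-13}{18(y^3-y^2-5y+3)}\Big).
\end{multline*}
It has nine distinct poles, so $L$ has simple spectrum, and the residues are the numbers $|f(0)|^2$. Let $u_1,u_2,u_3$ be the roots of $u^3-91u^2+235u-141$. For every curve $X$ of genus $g\geq2$ in characteristic $3$, we obtain
\begin{align*}
\deg\Ver_{\mathrm{Sp}_4,X}={}&6^{g-1}+9^{g-1}+12^{g-1}+36^{g-1}\\
&+(24+12\sqrt3)^{g-1}+(24-12\sqrt3)^{g-1}+\sum_{i=1}^3(6u_i)^{g-1}.
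\end{align*}
This equals $657$ for $g=2$ and $284769$ for $g=3$.
\end{exa}

\end{document}
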